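\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cone}{\mathrm{cone}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\Shadow}{\textsc{Shadow}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{algorithm}{Algorithm}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title{Geometric Random Ray}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We give a randomized simplex algorithm that solves a linear program with $n$
variables and the $\delta$-distance property in
$\tO(\min\{n^{2.5}/\delta,\,n^2/\delta^2\})$ expected pivots, Phase~1 included.
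Eisenbrand and Vempala proved a bound polynomial in $n/\delta$, and Dadush and
H\"ahnle lowered it to $\tO(n^3/\delta)$ for Phase~2.

If the positive optimal dual multipliers are within a polynomial factor of each
other, our Phase~2 needs only $\tO(\min\{n^{1.5}/\delta,\,n/\delta^2\})$ pivots.
The same expression bounds the diameter of the polytope. For every
$\delta\geq 1/\sqrt n$ we show that it is optimal up to logarithmic factors.

The method also bounds the diameter of a polyhedron with sub-determinants at most
$\Delta$ by $O(n^2\Delta\log(n\Delta))$. For totally unimodular matrices this
improves $O(n^3\log n)$ to $O(n^2\log n)$, which is tight up to the logarithm.
\end{abstract}

\section{Introduction}

This paper is about the number of pivots that the simplex algorithm needs for a
linear program
\begin{equation}\label{eq:lp}
  \max\{c^Tx \colon Ax\leq b\}
\end{equation}
whose matrix $A\in\R^{m\times n}$ has rank $n\geq2$ and rows $a_1,\dots,a_m$.
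Scale the rows to Euclidean length one. The \emph{$\delta$-distance property} of
Brunsch and R\"oglin~\cite{BR} is the following condition.
\begin{quote}
  Whenever a subspace is spanned by rows of $A$, each row of $A$ either belongs
  to it or is at distance at least $\delta$ from it.
\end{quote}
Eisenbrand and Vempala~\cite{EV} showed that $\mathrm{poly}(n,1/\delta)$ pivots
suffice under this condition. To our knowledge the best bounds so far are those
of Dadush and H\"ahnle~\cite{DH}. They need $O(n^3L/\delta)$ pivots from a given
vertex and $O(mn^3L/\delta)$ pivots to find a vertex, and they bound the diameter
by $O(n^2L/\delta)$. Here and below
\[
  L=\ln\frac{2n}{\delta},\qquad
  D=\frac n\delta\cdot\min\Big\{\sqrt n,\ \frac1\delta\Big\},
\]
and $\tO$ hides a fixed power of $L$.

Let $c=\sum_{j\in B^*}\mu_ja_j$, where $B^*$ is an optimal basis. The
\emph{number of scales} $s$ is the least number of intervals of the form
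$[r,\,2nr/\delta]$ that cover the positive multipliers $\mu_j$. Note that
$s\leq n$.

\begin{theorem}\label{thm:main}
  There is a randomized pivot rule, which is not told $\delta$, with the
  following guarantees under the $\delta$-distance property.
  \begin{enumerate}[a)]
  \item If the feasible region is a polytope and a vertex is given, it reaches an
    optimal vertex after $\tO(sD)$ pivots in expectation.
  \item Without these two assumptions, it solves~\eqref{eq:lp} with $\tO(nD)$
    pivots in expectation, Phase~1 included.
  \end{enumerate}
  Each pivot takes $O(mn)$ arithmetic operations.
\end{theorem}

Even for $s=n$, part a) gains a factor $\max\{\sqrt n,n\delta\}$ over~\cite{DH},
up to logarithms. The quantity $D$ is the right one in the whole range
$\delta\geq1/\sqrt n$.

\begin{theorem}\label{thm:diam}
  A polytope with the $\delta$-distance property has diameter $\tO(D)$. For all
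  $n\geq2$ and $0<\delta\leq1$, some simple polytope with this property has
  diameter $\Omega\big(n/\delta+\min\{n^2,\,n/\delta^2\}\big)$.
\end{theorem}

So for $\delta\geq1/\sqrt n$ the largest diameter is $n/\delta^2$ up to
logarithmic factors. In that range, no pivot rule improves on
Theorem~\ref{thm:main}\,a) for bounded $s$ by more than such factors. For
objectives with many scales we do not reach the lower bound. The factor $s$
remains, and Proposition~\ref{prop:scales} shows that our rule really pays it.

\medskip
The original motivation for the $\delta$-distance property comes from matrices
with small sub-determinants. A \emph{basis} is a set $B$ of $n$ indices of
linearly independent rows, and $A_B$ is the corresponding sub-matrix. The
\emph{circuit imbalance} $\kappa$ of a matrix $A$, whose rows need not have length
one, is the largest absolute value of an entry of $AA_B^{-1}$ over all bases $B$.
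If $A$ is integral and its $n\times n$ sub-determinants are at most $\Delta$ in
absolute value, then $\kappa\leq\Delta$ by Cramer's rule.

\begin{theorem}\label{thm:kappa}
  Let $A$ have circuit imbalance $\kappa$.
  \begin{enumerate}[a)]
  \item Every polyhedron $\{x\colon Ax\leq b\}$, bounded or not, has diameter at
    most $8\kappa\,n(n+1)(1+\ln(n\kappa))$.
  \item The program~\eqref{eq:lp} can be solved with
    $O(n^3\kappa\ln^{3}(n\kappa))$ pivots in expectation.
  \end{enumerate}
\end{theorem}

Totally unimodular matrices have $\kappa=1$. Their polyhedra therefore have
diameter $O(n^2\log n)$, while Balinski's dual transportation
polyhedra~\cite{Bal} have diameter $\Omega(n^2)$.

\subsection*{Related work}

Dyer and Frieze~\cite{DF} used a random walk on objective functions to solve
totally unimodular programs. Bonifas et al.~\cite{BDEHN} bounded the diameter by
a polynomial in $n$ and $\Delta$. The algorithm of~\cite{EV} combines these two
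lines of work. It runs a walk of $O(n^{5.5}/\delta^3)$ steps, identifies one row
of the optimal basis, and repeats in a lower dimension. Brunsch, Gro{\ss}wendt and
R\"oglin~\cite{BGR} obtained $\tO(mn^3/\delta^2)$ pivots with the shadow vertex
rule~\cite{Bor}.

The work closest to ours is~\cite{DH}. From it we take the plan of travelling
through a randomly perturbed objective, and the idea of charging the facets of a
normal cone to its measure. Dadush and H\"ahnle trace that idea to Bonifas and
Dadush~\cite{BD}. A random intermediate objective also appears in the smoothed
analysis of Bach and Huiberts~\cite{BH}. The Phase~2 and diameter bounds
of~\cite{DH} assume the $\delta$-distance property only for feasible bases. We
assume it for all bases, as~\cite{EV} does, and this is the source of our gain.
Such a matrix has few rows, by a theorem of Dadush et al.~\cite{DEPRS} that was
sharpened by Kroeker and Lund~\cite{KL}. We show that its rows also span few
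hyperplanes.

In terms of sub-determinants, \cite{DH} gives the diameter bound
$O(n^3\Delta^2\log(n\Delta))$ and one more factor $n$ for the number of pivots. A
change of coordinates makes the dependence on $\Delta$ linear, see~\cite{Blu}
and, for circuit imbalances, \cite{ENV}. Narayanan, Shah and Srivastava~\cite{NSS}
proved a bound for polytopes with integral data that is nearly quadratic in $n$
but depends on the size of $b$. Our bounds hold for every real $b$.

\subsection*{Assumptions}

We work with real arithmetic and exact Gaussian samples, and we take $c\neq0$.
The polyhedron $P=\{x\colon Ax\leq b\}$ is assumed to be non-degenerate, so no
point of $P$ has more than $n$ tight constraints. The usual lexicographic
perturbation of $b$ achieves this. It leaves $A$ unchanged and does not decrease
the diameter. The number $s$ refers to the perturbed program.

Whenever $\delta$ appears, the rows have length one and are pairwise distinct,
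since of several equal rows only the tightest matters. It suffices to verify the
$\delta$-distance property for hyperplanes. Indeed, a subspace spanned by rows
that misses $a_j$ extends to a hyperplane spanned by rows that misses $a_j$.

\section{Rows that remain in the basis}\label{sec:prox}

In this section $A$ is any matrix of rank $n$, and $P\neq\emptyset$. For a basis
$B$ and $y\in\R^n$, write
\[
  y=\sum_{i\in B}\lambda_i^B(y)\,a_i .
\]
The vertex of a feasible basis $B$ maximizes $y^Tx$ exactly when $y$ lies in the
\emph{normal cone} $C_B=\cone\{a_i\colon i\in B\}$. The normal cones have disjoint
interiors, and their union is $\Sigma=\cone\{a_1,\dots,a_m\}$. Two of them share a
facet exactly when their vertices are adjacent. If $P$ is a polytope, then
$\Sigma=\R^n$.

We measure perturbations of the objective in the norm
\[
  \nu(y)=\max\{|\lambda_i^B(y)|\colon B\text{ a basis},\ i\in B\}.
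\]
The circuit imbalance is $\kappa=\max_j\nu(a_j)\geq1$.

Let $U$ contain one unit normal of each hyperplane spanned by rows. If $u\in U$
is orthogonal to the rows in $B\setminus\{i\}$, then
$\lambda_i^B(y)=u^Ty/u^Ta_i$. The $\delta$-distance property thus gives
\begin{equation}\label{eq:nu}
  \nu(y)\leq\frac1\delta\max_{u\in U}|u^Ty|,\qquad
  \kappa\leq\frac1\delta,\qquad
  |\lambda_i^B(a_j)|\in\{0\}\cup[\delta,1/\delta].
\end{equation}

The next lemma says that a row with a large multiplier cannot leave the basis
under a small change of the objective. It is a form of the proximity theorem of
Cook et al.~\cite{CGST} and of~\cite[Lemma~2]{EV}. The proof is in the appendix.

\begin{lemma}\label{lem:prox}
  Let $B^*$ be a feasible basis and $c=\sum_{j\in B^*}\mu_ja_j$ with $\mu\geq0$.
  Let $J$ be a subset of a feasible basis and $y\in\cone\{a_l\colon l\in J\}$.
  Then $\mu_j\leq\nu(y-c)$ for all $j\in B^*\setminus J$.
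\end{lemma}

The algorithms in~\cite{EV,DH} use such a statement to fix a row and restart. We
use it only in the analysis, which is why our rule does not need $\delta$.

\section{A random ray controls the pivots}\label{sec:alg}

Let $B$ be a feasible basis with $p\in C_B$. The shadow vertex rule keeps track of
the normal cone that contains $p+tq$ as $t$ grows from $0$ to $\infty$.
\begin{quote}
  $\Shadow(B,p,q)$: While $\lambda^B(q)$ has a negative entry, take among the $i$
  with $\lambda^B_i(q)<0$ one that minimizes
  $\lambda_i^B(p)/|\lambda_i^B(q)|$, and pivot it out of $B$. Return $B$.
\end{quote}
The returned basis is optimal for $q$. Maintaining the tableau costs $O(mn)$
operations per pivot. Our algorithm calls this procedure twice.

\medskip\noindent
\fbox{\begin{minipage}{0.96\linewidth}
\begin{algorithm}[Geometric random ray]\label{alg}
~\\
\textbf{Input:} A program~\eqref{eq:lp} over a polytope, and a feasible basis $B_0$.\\
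\textbf{Output:} An optimal basis.
\begin{enumerate}
\item Draw a standard Gaussian vector $X\in\R^n$ and put $d=\sum_{i\in B_0}a_i$.
\item Compute $B_1=\Shadow(B_0,d,X)$.
\item Return $\Shadow(B_1,X,c)$.
\end{enumerate}
\end{algorithm}
\end{minipage}}
\medskip

The ray $d+tX$ visits the same cones as the ray $X+td$, in reverse order. Both
calls therefore follow a ray that starts at $X$ and has a fixed direction.

Let $X$ have any density on $\Sigma$, and fix a direction $q\in\Sigma$. Almost
surely, $X$ lies on no hyperplane spanned by rows, and the line $X+\R q$ meets no
subspace spanned by $n-2$ rows. The ray $X+tq$ then stays in the interior of
$\Sigma$ and passes from cone to cone through relative interiors of facets. So it
describes a path in the graph of $P$, with one pivot for each cone that it enters.

The analysis needs the density to decay slowly in the directions of the rows. Given a
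function $\Lambda\colon\R^n\to[1,\infty)$, call a density $f$
\emph{$\Lambda$-smooth} if
\begin{equation}\label{eq:smooth}
  \Lambda(x)f(x)\leq4\,\Lambda(x+\sigma a_j)f(x+\sigma a_j)
  \qquad\text{for all $x$, all $j$ and } 0\leq\sigma\leq1/\Lambda(x).
\end{equation}

\begin{lemma}\label{lem:smooth}
  If the rows have length one, then the standard Gaussian density is
  $\Lambda$-smooth for $\Lambda(x)=2+\max_j|a_j^Tx|$.
\end{lemma}

\begin{proof}
  Since $\sigma\leq1/2$, we have
  $\Lambda(x+\sigma a_j)\geq\Lambda(x)-\frac12\geq\frac34\Lambda(x)$. Moreover
  \[
    f(x+\sigma a_j)/f(x)=\exp(-\sigma a_j^Tx-\sigma^2/2)
    \geq\exp(-\sigma\Lambda(x))\geq1/e .
  \]
  The claim follows from $4e/3<4$.
\end{proof}

\section{Analysis of the ray}\label{sec:analysis}

We first bound the number of cones that a random ray enters, for an arbitrary
matrix and an arbitrary smooth density. We then evaluate the bound for two
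densities.

\subsection*{Bounding the number of crossings}

We say that the ray $\{X+tc\colon t\geq0\}$ \emph{enters} a cone if it meets the
cone and $X$ lies outside of it. The set $\mathcal B$ in the next lemma consists
of all feasible bases, except in Phase~1.

\begin{lemma}\label{lem:cross}
  Let $X$ have a $\Lambda$-smooth density $f$. Let $B^*$ be a feasible basis and
  $c=\sum_{j\in B^*}\mu_ja_j$ with $\mu\geq0$. Suppose that the positive $\mu_j$
  are covered by intervals $[r_g,Qr_g]$, $g=1,\dots,s$, where $Q\geq1$ and $r_g>0$.

  For a set $\mathcal B$ of feasible bases, let $N$ be the number of cones $C_B$,
  $B\in\mathcal B$, that the ray $X+tc$ enters. Let $\mathcal E$ be the event that
  the ray meets at least one of these cones. Then
  \[
    \E[N]\leq4ns\,\big(1+\ln(n\kappa Q)\big)\;
    \E\big[\Lambda(X)\,(\nu(X)+\kappa)\,\one_{\mathcal E}\big].
  \]
\end{lemma}

\begin{proof}
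  For $t>0$ and $v\geq0$ define
  \[
    \varphi_t(v)=\sum_{g=1}^s\min\{v/t,\ n\kappa Qr_g\}\cdot\one[tr_g\leq v].
  \]
  This function is non-decreasing in $v$. Splitting the integral of the $g$-th
  term at $t=v/(n\kappa Qr_g)$ gives
  \begin{equation}\label{eq:int}
    \int_0^\infty\varphi_t(v)\,dt=s\,v\,\big(1+\ln(n\kappa Q)\big).
  \end{equation}

  \emph{The speed of a crossing.} Let $B$ be a feasible basis, $i\in B$ and
  $J=B\setminus\{i\}$. We claim that for $t>0$,
  \begin{equation}\label{eq:speed}
    x+tc\in\cone\{a_l\colon l\in J\}\quad\Longrightarrow\quad
    \lambda_i^B(c)\leq\varphi_t(\nu(x)).
  \end{equation}
  First, $\lambda_i^B(x+tc)=0$ gives $\lambda_i^B(c)\leq\nu(x)/t$. Second, apply
  Lemma~\ref{lem:prox} to the objective $tc$ and to $y=x+tc$. Every $j\in B^*$
  with $t\mu_j>\nu(x)$ lies in $J$ and hence has $\lambda_i^B(a_j)=0$. Therefore
  \[
    \lambda_i^B(c)=\sum_{j\in B^*}\mu_j\lambda_i^B(a_j)
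    \leq\kappa\sum_{j\colon t\mu_j\leq\nu(x)}\mu_j
    \leq\sum_{g=1}^s n\kappa Qr_g\,\one[tr_g\leq\nu(x)].
  \]
  The two bounds imply~\eqref{eq:speed}, because
  $\min\{\alpha,\sum_g\beta_g\}\leq\sum_g\min\{\alpha,\beta_g\}$ for non-negative
  numbers.

  \emph{One facet.} If the ray enters $C_B$, then at its first point in $C_B$ we
  have $\lambda_i^B=0$ for some $i$ with $\lambda_i^B(c)>0$. Fix $B$ and such an
  $i$, and let $p_{B,i}$ be the probability that the ray meets the facet
  $\lambda_i^B=0$ of $C_B$ at a time $t>0$. The starting points for which this
  happens are
  \[
    x=\sum_{l\in J}\alpha_la_l-tc,\qquad \alpha\in\R^J_{\geq0},\ t>0 .
  \]
  This linear parametrization has Jacobian $\lambda_i^B(c)\,|\det A_B|$.
  By~\eqref{eq:speed},
  \begin{equation}\label{eq:facet}
    p_{B,i}\leq|\det A_B|\int_0^\infty\!\!\int_{\R^J_{\geq0}}
    \varphi_t(\nu(x))\,f(x)\,d\alpha\,dt .
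  \end{equation}
  Put $h_t(x)=4\Lambda(x)f(x)\,\varphi_t(\nu(x)+\kappa)$. For $0\leq\sigma\leq1$
  we have $\nu(x)\leq\nu(x+\sigma a_i)+\kappa$. Together with~\eqref{eq:smooth}
  and the monotonicity of $\varphi_t$, this gives
  \[
    \varphi_t(\nu(x))f(x)
    =\int_0^{1/\Lambda(x)}\varphi_t(\nu(x))\Lambda(x)f(x)\,d\sigma
    \leq\int_0^\infty h_t(x+\sigma a_i)\,d\sigma .
  \]
  The map $(\alpha,\sigma)\mapsto\sum_{l\in J}\alpha_la_l+\sigma a_i$ parametrizes
  $C_B$ with Jacobian $|\det A_B|$. So~\eqref{eq:facet} yields
  \[
    p_{B,i}\leq\int_0^\infty\!\!\int_{C_B}h_t(y-tc)\,dy\,dt .
  \]

  \emph{All facets.} Sum over at most $n$ indices $i$ and over $B\in\mathcal B$.
  The cones have disjoint interiors. If $x+tc$ lies in one of them, then
  $\mathcal E$ holds for the starting point $x$. Hence
  \[
    \E[N]\leq n\int_0^\infty\!\!\int_{\R^n}h_t(x)\,\one_{\mathcal E}(x)\,dx\,dt .
  \]
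  Integrating over $t$ first and using~\eqref{eq:int} completes the proof.
\end{proof}

\subsection*{Bounding the Gaussian terms}

For a Gaussian vector, $\Lambda(X)$ is governed by the number of rows and $\nu(X)$
by the number of hyperplanes. The first number is bounded by the following result.

\begin{theorem}[{\cite[Theorem~1.1]{DEPRS}}]\label{thm:rows}
  If $k\geq4$, then a family of pairwise non-collinear vectors that spans $\R^k$
  and has circuit imbalance $\kappa$ has at most $\pi k^4\kappa$ members.
\end{theorem}

Adding three new coordinates together with their unit vectors does not change
$\kappa$. At most two of our rows lie on a common line, so~\eqref{eq:nu} gives
\begin{equation}\label{eq:m}
  m\leq2\pi(n+3)^4/\delta,\qquad\text{and thus}\qquad\ln m=O(L).
\end{equation}

The obvious bound on the number of hyperplanes is $m^{n-1}$. The $\delta$-distance
property allows us to replace the exponent by $4/\delta^2$. The argument is that
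of the perceptron convergence theorem~\cite{Nov}.

\begin{lemma}\label{lem:hyper}
  Under the $\delta$-distance property, $|U|\leq(2m+1)^{4/\delta^2}$.
\end{lemma}

\begin{proof}
  Fix $u\in U$ and start with $z=0$. As long as some row satisfies
  $|a_j^T(u-z)|\geq\delta/2$, add $\pm(\delta/2)a_j$ to $z$, with the sign of
  $a_j^T(u-z)$. Each step lowers $\|u-z\|^2$ by at least
  $\delta^2/2-\delta^2/4=\delta^2/4$. So there are at most $4/\delta^2$ steps, and
  the final $z$ is one of at most $(2m+1)^{4/\delta^2}$ vectors.

  At the end, $|a_j^Tu-a_j^Tz|<\delta/2$ for every $j$, and $|a_j^Tu|$ is either
  zero or at least $\delta$. Hence the rows orthogonal to $u$ are exactly those
  with $|a_j^Tz|<\delta/2$. They span $u^\perp$, so $z$ determines $u$.
\end{proof}

Let $X$ be standard Gaussian and let $V$ be a finite set of unit vectors. Since
$\E\exp((v^TX)^2/4)=\sqrt2$ and $\E\|X\|^2=n$, Jensen's inequality gives
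\[
  \E\max_{v\in V}(v^TX)^2\leq\min\{n,\ 4\ln(\sqrt2\,|V|)\}.
\]
Apply this to the rows and to $U$. With $\Lambda$ as in Lemma~\ref{lem:smooth},
the Cauchy--Schwarz inequality, \eqref{eq:nu}, \eqref{eq:m} and
Lemma~\ref{lem:hyper} give
\begin{equation}\label{eq:gauss}
  nL\cdot\E\big[\Lambda(X)(\nu(X)+\kappa)\big]=O(D^*),\qquad
  D^*:=\frac{nL}{\delta}\sqrt{\min\{n,L\}\cdot\min\{n,L/\delta^2\}} .
\end{equation}
Note that $D^*\leq DL^2$. Also $D^*\leq n^2L/\delta$, so the next bound is never
worse than that of~\cite{DH}, even with the logarithms taken into account.

\begin{theorem}\label{thm:precise}
  Algorithm~\ref{alg} returns an optimal basis after $O(sD^*)$ pivots in
  expectation. A polytope with the $\delta$-distance property has diameter
  $O(D^*)$.
\end{theorem}

\begin{proof}
  Apply Lemma~\ref{lem:cross} with $Q=2n/\delta$, so that
  $\ln(n\kappa Q)\leq2L$. All multipliers of $d$ in the basis $B_0$ equal one.
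  By~\eqref{eq:gauss}, step~2 takes $O(D^*)$ pivots and step~3 takes $O(sD^*)$
  pivots in expectation.

  To join two given vertices, start at the first and let $c$ be the sum of the
  tight rows of the second. The second vertex is then the unique optimum, and
  $s=1$.
\end{proof}

This proves Theorem~\ref{thm:main}\,a) and the upper bound in
Theorem~\ref{thm:diam}. Part b) of Theorem~\ref{thm:main} is proved in the
appendix, with the bound $O(nLD^*)$.

\subsection*{Bounded sub-determinants}

For Theorem~\ref{thm:kappa}\,a) we replace the Euclidean ball by the convex hull
of the rows.

\begin{proof}[Proof of Theorem~\ref{thm:kappa}]
  a) Let $\|\cdot\|_K$ be the norm with unit ball
  $K=\mathrm{conv}\{\pm a_1,\dots,\pm a_m\}$. Let $X$ have density proportional to
  $\exp(-\|x\|_K)$ on $\Sigma$ and zero elsewhere. Since
  $\Sigma+\sigma a_j\subseteq\Sigma$ for $\sigma\geq0$ and $\|a_j\|_K\leq1$, this
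  density is $\Lambda$-smooth for $\Lambda\equiv1$.

  The norm $\nu$ is at most $\kappa$ on the vertices of $K$, so
  $\nu\leq\kappa\|\cdot\|_K$. The volume of $\Sigma\cap rK$ is proportional to
  $r^n$. Hence $\|X\|_K$ has density proportional to $r^{n-1}e^{-r}$ and mean $n$.

  For a feasible basis $B$ let $d=\sum_{i\in B}a_i$. The ray $X+td$ describes a
  path from the vertex that maximizes $X^Tx$ to the vertex of $B$. By
  Lemma~\ref{lem:cross} with $s=Q=1$, its expected length is at most
  $4n(1+\ln(n\kappa))\,\kappa(n+1)$. Two such paths with the same $X$ connect any
  two given vertices.

  b) Khachiyan's rounding algorithm~\cite{Kha} computes, with a number of
  operations polynomial in $m$ and $n$, weights $p_j\geq0$ with $\sum_jp_j\leq2n$
  such that $H=\sum_jp_ja_ja_j^T$ is invertible and $a_j^TH^{-1}a_j\leq1$ for all
  $j$. Replace each $a_j$ by $H^{-1/2}a_j$ and $c$ by $H^{-1/2}c$. This change of
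  coordinates preserves $\kappa$. Afterwards $\|a_j\|\leq1$ and
  $\sum_jp_ja_ja_j^T=I$.

  Take a hyperplane spanned by rows and a row $a_i$ outside of it. Let $w$ be the
  normal with $a_i^Tw=1$. Then $w$ is a column of $A_B^{-1}$ for some basis $B$,
  so
  \[
    \|w\|^2=\sum_jp_j(a_j^Tw)^2\leq2n\kappa^2 .
  \]
  The distance of $a_i$ from the hyperplane is $1/\|w\|$, and scaling $a_i$ to
  length one does not decrease it. So the $\delta$-distance property holds with
  $\delta=1/(\sqrt{2n}\,\kappa)$. Finally
  $nLD^*\leq n^{2.5}L^{2.5}/\delta=O(n^3\kappa\ln^3(n\kappa))$.
\end{proof}

\section{Lower bounds}\label{sec:lower}

\subsection*{Polytopes of large diameter}

We start from a dual transportation polyhedron of quadratic diameter, as
in~\cite{Bal}, and make it bounded by reflecting it in the coordinate hyperplanes.
For $k\geq1$ put
\[
  b_{ij}=(k+1)(i+j)-ij\qquad(0\leq i,j\leq k).
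\]
With variables $x_1,\dots,x_k,y_1,\dots,y_k$ and constants $x_0=y_0=0$, define
\[
  Q_k=\{x_i+y_j\leq b_{ij}\text{ for all }(i,j)\neq(0,0)\},\qquad
  P_k=\{|x_i|+|y_j|\leq b_{ij}\text{ for all }(i,j)\neq(0,0)\}.
\]
The matrix of $Q_k$ is totally unimodular. The polytope $P_k$ is described by one
linear inequality for each choice of signs of the variables that occur.

\begin{lemma}\label{lem:lower}
  Both $Q_k$ and $P_k$ are simple and have diameter at least $k^2$. The matrix of
  $P_k$ has the $\delta$-distance property with $\delta=1/(2\sqrt k)$.
\end{lemma}

\begin{proof}
  For a point of $Q_k$ let $T=\{(i,j)\colon x_i+y_j=b_{ij}\}$, a set that contains
  $(0,0)$. If $(i,j')$ and $(i',j)$ were both in $T$ with $i<i'$ and $j<j'$, then
  \[
    b_{ij'}+b_{i'j}=(x_i+y_j)+(x_{i'}+y_{j'})\leq b_{ij}+b_{i'j'}
    =b_{ij'}+b_{i'j}-(i'-i)(j'-j),
  \]
  which is false. So $T$ is a chain in the product order and has at most $2k+1$
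  elements. A vertex has at least $2k$ tight inequalities. It therefore has
  exactly $2k$, and its set $T$ is a monotone lattice path from $(0,0)$ to
  $(k,k)$.

  The paths of adjacent vertices differ in at most one point. Hence
  $\Phi=\sum_{(i,j)\in T}i$ changes by at most one along an edge. The point with
  $x_i=(k+1)i$ and $y_j=j$ has slacks $(k-i)j$. It is a vertex with
  $\Phi=k(k+1)/2+k^2$. Exchanging $x$ and $y$ gives a vertex with
  $\Phi=k(k+1)/2$. These two vertices are at distance at least $k^2$.

  At a vertex of $P_k$, each variable $x_i$ occurs in a tight inequality. For the
  corresponding $j$,
  \[
    |x_i|=b_{ij}-|y_j|\geq b_{ij}-b_{0j}=i(k+1-j)>0 .
  \]
  In the same way every $y_j$ with $j\geq1$ is non-zero. Let $T$ be the set that
  belongs to the point $(|x|,|y|)\in Q_k$. Each pair in $T\setminus\{(0,0)\}$ then
  accounts for exactly one tight inequality of $P_k$. The argument above applies
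  without change, with the same two vertices.

  Finally, the normal $w$ of a hyperplane spanned by rows of $P_k$ is determined
  up to scaling by equations of the form $w_p=0$ and $w_p=\pm w_q$. The sign
  vector of $w$ solves the same equations, so we may take
  $w\in\{0,\pm1\}^{2k}$. A row $a$ outside of the hyperplane has $|a^Tw|\geq1$ and
  $\|a\|\,\|w\|\leq\sqrt2\cdot\sqrt{2k}$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:diam}]
  Products of polytopes preserve simplicity and the $\delta$-distance property,
  and their diameters add. We fill up missing dimensions with segments.

  A regular polygon with $q=2\lfloor2/\delta\rfloor$ sides has the
  $\delta$-distance property, because $\sin(2\pi/q)\geq4/q\geq\delta$. Its
  diameter is $q/2\geq1/\delta$. A product of $\lfloor n/2\rfloor$ such polygons
  has diameter $\Omega(n/\delta)$. This settles the case $\delta>1/2$.

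  For $\delta\leq1/2$ let
  $k=\min\{\lfloor n/2\rfloor,\lfloor1/(4\delta^2)\rfloor\}$. By
  Lemma~\ref{lem:lower}, a product of $\lfloor n/(2k)\rfloor$ copies of $P_k$ has
  the $\delta$-distance property and diameter at least
  $nk/4=\Omega(\min\{n^2,n/\delta^2\})$. We take the better of the two examples.
\end{proof}

\subsection*{Objectives with many scales}

For constant $\delta$ we have $D=\Theta(n)$. The next example shows that no
sharper analysis can remove the factor $s$ from Theorem~\ref{thm:main}\,a).

\begin{proposition}\label{prop:scales}
  For infinitely many $n$ there is a linear program over a simple polytope with
  $\delta=1/\sqrt2$ on which Algorithm~\ref{alg} makes $\Omega(n^2)$ pivots in
  expectation.
\end{proposition}

\begin{proof}
  Let $h\geq3$ be odd and $n=3h-1$. Inside the hyperplane $\sum_ix_i=0$ of
  $\R^{3h}$, consider the polytope given by $|x_i|\leq w_i$. The first $2h$
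  coordinates form pairs with $w_{2l-1}=w_{2l}=4^{-l}$. The remaining $h$
  coordinates are called \emph{light} and have $w_i=4^{-h}/h$. No signed sum of
  all the $w_i$ vanishes, so the program is non-degenerate. The hyperplanes
  spanned by rows have normals $(e_i-e_j)/\sqrt2$, which gives the claimed
  $\delta$.

  Let $c_{2l-1}=-c_{2l}=R^{-l}$, and let $c$ be zero on the light coordinates. We
  may take $X$ to be standard Gaussian in $\R^{3h}$, since only its projection to
  the hyperplane matters. A maximizer of $y^Tx$ has a threshold $\theta$ such that
  $x_i=w_i$ if $y_i>\theta$ and $x_i=-w_i$ if $y_i<\theta$.

  Fix $X$, let $0\leq l<h$, and consider $y=X+t_lc$ with $t_l=R^{l+1/2}$. As
  $R\to\infty$, the two entries of each of the first $l$ pairs tend to $+\infty$
  and $-\infty$. All other entries tend to those of $X$. Suppose that both entries
  of $X$ in pair $l+1$ exceed $1$, and that $R$ is large. If $\theta\leq1$, then
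  each of the first $l$ pairs contributes at least $0$ to $\sum_ix_i$. Pair $l+1$
  contributes $2\cdot4^{-l-1}$, which is more than the total weight of all later
  coordinates. This contradicts $\sum_ix_i=0$.

  So $\theta>1$, and every light coordinate with $|X_i|<1$ is at its lower bound.
  Symmetrically, these coordinates are at their upper bounds if both entries of
  $X$ in pair $l+1$ are below $-1$.

  For each $l\leq h-2$, with constant probability the first case occurs at $t_l$
  and the second at $t_{l+1}$. Independently of this, the expected number of light
  coordinates with $|X_i|<1$ is at least $h/2$. Each of them needs its own pivot
  between $t_l$ and $t_{l+1}$. Sum over $l$. By Fatou's lemma, the expected number
  of pivots is $\Omega(h^2)$ for large $R$.
\end{proof}

\subsection*{Remarks}

\begin{remark}
  The statement one would most like is a rule with $\tO(D)$ pivots for every
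  objective. We have not proved or disproved this for rules that do not look
  ahead. A rule that first computes an optimal basis, for instance by simulating
  Algorithm~\ref{alg}, can replace $c$ by the sum of the rows of that basis. It
  then makes $\tO(D)$ pivots and runs in expected polynomial time. This saves no
  computation, so we do not regard it as an answer.
\end{remark}

\begin{remark}
  For $\delta<1/\sqrt n$, Theorem~\ref{thm:diam} leaves the largest diameter
  between $\Omega(n^2+n/\delta)$ and $\tO(n^{1.5}/\delta)$. For totally unimodular
  polyhedra, only the factor $\log n$ between Theorem~\ref{thm:kappa}\,a) and the
  polyhedra $Q_k$ remains open.
\end{remark}

{\small
\begin{thebibliography}{99}

\bibitem{AKS} I.~Adler, R.~M. Karp and R.~Shamir. A simplex variant solving an
$m\times d$ linear program in $O(\min(m^2,d^2))$ expected number of pivot steps.
\emph{J. Complexity} 3, 1987.

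\bibitem{BH} E.~Bach and S.~Huiberts. Optimal smoothed analysis of the simplex
method. arXiv:2504.04197, 2025.

\bibitem{Bal} M.~L. Balinski. The Hirsch conjecture for dual transportation
polyhedra. \emph{Math. Oper. Res.} 9, 1984.

\bibitem{Blu} M.~Bludov, D.~Gribanov, M.~Klimenko, A.~Kupavskii, Z.~L\'angi,
A.~Rogozin and V.~Voronov. On the vertices of $\Delta$-modular polyhedra.
arXiv:2506.12774, 2025.

\bibitem{BD} N.~Bonifas and D.~Dadush. Short paths on the Voronoi graph and
closest vector problem with preprocessing. \emph{SODA}, 2015.

\bibitem{BDEHN} N.~Bonifas, M.~Di~Summa, F.~Eisenbrand, N.~H\"ahnle and
M.~Niemeier. On sub-determinants and the diameter of polyhedra. \emph{Discrete
Comput. Geom.} 52, 2014.

\bibitem{Bor} K.~H. Borgwardt. \emph{The Simplex Method: A Probabilistic
Analysis}. Springer, 1987.

\bibitem{BGR} T.~Brunsch, A.~Gro{\ss}wendt and H.~R\"oglin. Solving totally
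unimodular LPs with the shadow vertex algorithm. \emph{STACS}, 2015.

\bibitem{BR} T.~Brunsch and H.~R\"oglin. Finding short paths on polytopes by the
shadow vertex algorithm. \emph{ICALP}, 2013.

\bibitem{CGST} W.~Cook, A.~M.~H. Gerards, A.~Schrijver and \'E.~Tardos.
Sensitivity theorems in integer linear programming. \emph{Math. Program.} 34, 1986.

\bibitem{DEPRS} D.~Dadush, F.~Eisenbrand, R.~Pinchasi, T.~Rothvoss and N.~Singer.
Excluding a line minor via design matrices and column number bounds for the
circuit imbalance measure. arXiv:2510.20301, 2025.

\bibitem{DH} D.~Dadush and N.~H\"ahnle. On the shadow simplex method for curved
polyhedra. \emph{Discrete Comput. Geom.} 56, 2016. arXiv:1412.6705.

\bibitem{DF} M.~Dyer and A.~Frieze. Random walks, totally unimodular matrices,
and a randomised dual simplex algorithm. \emph{Math. Program.} 64, 1994.

\bibitem{EV} F.~Eisenbrand and S.~Vempala. Geometric random edge.
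\emph{Math. Program.} 164, 2017. arXiv:1404.1568.

\bibitem{ENV} F.~Ekbatani, B.~Natura and L.~A. V\'egh. Circuit imbalance measures
and linear programming. arXiv:2108.03616, 2021.

\bibitem{Kha} L.~G. Khachiyan. Rounding of polytopes in the real number model of
computation. \emph{Math. Oper. Res.} 21, 1996.

\bibitem{KL} M.~E. Kroeker and B.~Lund. Ordinary lines, point degrees, and
matroid density. arXiv:2610.21415, 2026.

\bibitem{NSS} H.~Narayanan, R.~Shah and N.~Srivastava. A spectral approach to
polytope diameter. \emph{ITCS}, 2022.

\bibitem{Nov} A.~B.~J. Novikoff. On convergence proofs on perceptrons.
\emph{Symposium on the Mathematical Theory of Automata}, 1962.

\bibitem{Sei} R.~Seidel. Small-dimensional linear programming and convex hulls
made easy. \emph{Discrete Comput. Geom.} 6, 1991.

\end{thebibliography}
}

\section{Appendix}

\begin{proof}[Proof of Lemma~\ref{lem:prox}]
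  Let $x^*$ be the vertex of $B^*$. By non-degeneracy, some point $x\in P$ has
  exactly the constraints in $J$ tight. Fix $j\in B^*\setminus J$. The vector
  $z=x^*-x$ satisfies $a_j^Tz>0$ and lies in the cone
  \[
    \{w\colon a_l^Tw\geq0\text{ for }l\in B^*,\quad a_l^Tw\leq0\text{ for }l\in J\}.
  \]
  This cone is pointed, because $B^*$ is a basis. So one of its extreme rays is
  generated by a vector $w$ with $a_j^Tw=1$. Being extreme, $w$ is orthogonal to
  $n-1$ linearly independent rows. Together with $a_j$ these form a basis $B'$,
  and $w^Tv=\lambda_j^{B'}(v)$ for all $v$. Now $w^Tc\geq\mu_j$ and $w^Ty\leq0$.
  Hence $\mu_j\leq w^T(c-y)\leq\nu(y-c)$.
\end{proof}

\subsection*{Phase 1}

We now prove Theorem~\ref{thm:main}\,b). As in~\cite{EV}, we start with a box and
add the constraints one at a time. We add them in random order and keep the vertex
optimal for one Gaussian objective. This combines the constraint-by-constraint
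method~\cite{AKS} with Seidel's backwards analysis~\cite{Sei}.

Choose any basis $B_0$ and let $Z=\{x\colon|a_i^Tx|\leq M,\ i\in B_0\}$. Here $M$
is a symbolic large number, so that all basic solutions of $Ax\leq b$ lie in the
interior of $Z$. In particular, $P$ is empty exactly when $P\cap Z$ is empty. We
relax the right-hand sides lexicographically, so that no $n+1$ of the bounding
hyperplanes have a common point. The rows of $Z$ are rows of $A$ up to sign.
Hence the values $\delta$, $\nu$, $\kappa$ and $\Lambda$ of the full matrix are
valid bounds for each of the polytopes
\[
  P_S=Z\cap\{x\colon a_j^Tx\leq b_j,\ j\in S\},\qquad S\subseteq\{1,\dots,m\}.
\]

Draw a standard Gaussian $X$ and an independent random order of the constraints.
If $P_S\neq\emptyset$, let $x_S$ be the almost surely unique maximizer of $X^Tx$
over $P_S$. The vertex $x_\emptyset$ is read off from the signs of
$\lambda^{B_0}(X)$.

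In iteration $k$, let $S$ consist of the first $k$ constraints and let $j$ be the
$k$-th one. If $x_{S\setminus j}$ satisfies constraint $j$, then it equals $x_S$.
Otherwise we follow the ray $X-ta_j$ on $P_{S\setminus j}$ with \Shadow, and we
stop as soon as an edge reaches the hyperplane $a_j^Tx=b_j$. At that moment
$X-ta_j$ lies in the cone of the $n-1$ rows that are tight on the edge. So $X$
lies in the cone of these rows and $a_j$, and the point reached is $x_S$. If no
edge reaches the hyperplane, then the minimum of $a_j^Tx$ over $P_{S\setminus j}$
exceeds $b_j$, and we report infeasibility.

To bound the cost, fix $S$ and $j\in S$. Let $\mathcal E_j$ be the event that
$P_{S\setminus j}\neq\emptyset$ and that $x_{S\setminus j}$ violates constraint
$j$. There are no pivots outside of $\mathcal E_j$. Let $\mathcal B$ be the set of
feasible bases of $P_{S\setminus j}$ whose vertices violate constraint $j$. All
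pivots of the iteration, except possibly the last, enter a cone of $\mathcal B$.
The value $a_j^Tx$ does not increase along the path, so the ray meets such a cone
only on the event $\mathcal E_j$.

By~\eqref{eq:nu}, the positive multipliers of $-a_j$ lie in $[\delta,1/\delta]$.
Lemma~\ref{lem:cross} with $s=1$ and $Q=\delta^{-2}$ therefore bounds the expected
number of pivots, for this $S$ and $j$, by
\begin{equation}\label{eq:phase1}
  O(nL)\cdot\E\big[\Lambda(X)(\nu(X)+\kappa)\,\one_{\mathcal E_j}\big].
\end{equation}

Almost surely, at most $n+1$ of the events $\mathcal E_j$, $j\in S$, occur. If
$P_S\neq\emptyset$, then $\mathcal E_j$ forces $j$ to be in the basis of $x_S$. If
$P_S=\emptyset$, then Helly's theorem gives a set $T\subseteq S$ with
$|T|\leq n+1$ and $P_T=\emptyset$, and $\mathcal E_j$ forces $j\in T$.

Given $S$, the index $j$ is uniform in $S$. Averaging~\eqref{eq:phase1} over $j$
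and using~\eqref{eq:gauss} shows that iteration $k$ takes $O(nD^*/k)$ pivots in
expectation. By~\eqref{eq:m}, the sum over $k\leq m$ is $O(nLD^*)$.

If the program is feasible, we now hold the vertex of $P\cap Z$ that is optimal
for $X$. Step~3 of Algorithm~\ref{alg} finds a vertex of $P\cap Z$ that is optimal
for $c$ with $O(nD^*)$ further pivots in expectation. If no row of $Z$ has a
positive multiplier there, then this point is optimal for~\eqref{eq:lp}.
Otherwise~\eqref{eq:lp} is unbounded. Indeed, a bounded program has an optimal
vertex in the interior of $Z$, and complementary slackness then forces all
multipliers of $Z$ to vanish. In total we make $O(nLD^*)=\tO(nD)$ pivots in
expectation. \qed

\end{document}
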